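\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\advance\hoffset-20mm \advance\textwidth40mm

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exas}[thm]{Examples}

\def\kk{{\Bbbk}}
\def\AA{{\mathbb A}}
\def\PP{{\mathbb P}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\Gm{{\mathbb G_{\mathrm m}}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fg{{\mathfrak g}}
\def\fh{{\mathfrak h}}
\def\fj{{\mathfrak j}}
\def\cB{{\mathcal B}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cU{{\mathcal U}}
\def\tK{\widetilde K}
\def\tL{\widetilde L}
\def\tP{\widetilde P}
\def\p{\partial}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Lie}{Lie}
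\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Jonq}{Jonq}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\sloppy
\title[Borel subgroups of Cremona groups]{Borel subgroups of Cremona groups\\ and their Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a rationally connected variety. We classify the Borel subgroups of $\Bir(X)$, and in particular those of the Cremona groups of all ranks. They correspond bijectively to the maximal flat towers on $X$; these are iterated fibrations in tori and affine spaces which are finite quotients of split ones. We show that a Borel subgroup is determined by its Lie algebra of rational vector fields, and that the Borel subgroups with a dense orbit form finitely many conjugacy classes. We list the Borel subgroups of $\Bir(\PP^3)$; twelve classes have a dense orbit.
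\end{abstract}
\maketitle
{\footnotesize \tableofcontents}

\section{Introduction}
Throughout, $\kk$ is an algebraically closed field of characteristic zero, $X$ is an irreducible $\kk$-variety of positive dimension, and $L=\kk(X)$. We identify $\Bir(X)$ with the group of $\kk$-automorphisms of $L$, and the Lie algebra of rational vector fields on $X$ with $\Der(L)$. By a \emph{Borel subgroup} we mean a maximal connected solvable subgroup, and by a \emph{Borel subalgebra} a maximal solvable Lie subalgebra.

The Borel subgroups of $\GL_n$ are the stabilizers of complete flags. They are conjugate, and they are recognized by their Lie algebras. One would like to know what becomes of these three facts for infinite-dimensional transformation groups. Much has been learned recently about $\Aut(X)$ for affine $X$. Its Borel subgroups are increasing unions of algebraic groups \cite{CKRVS26}. Arzhantsev and Zaidenberg \cite{AZ25} deduced that they are determined by their Lie algebras, and showed that these need not be Borel subalgebras. By \cite{CDR26}, they correspond to the maximal nested unipotent subgroups.

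This approach is not available for $\Bir(X)$, where a Borel subgroup may contain no algebraic subgroup of positive dimension. For a field $M$, let $\Jonq_n(M)$ be the de Jonqui\`eres group of all $M$-automorphisms of $M(x_1,\ldots,x_n)$ of the form
\[x_j\longmapsto a_jx_j+b_j,\qquad a_j,b_j\in M(x_1,\ldots,x_{j-1}),\quad a_j\ne0.\]
Popov \cite{Pop17} proved that $\Jonq_n(\kk)$ is a Borel subgroup of the Cremona group $\Bir(\PP^n)$, and raised the conjugacy problem for Borel subgroups. Furter and Hed\'en \cite{FH23} found all the Borel subgroups of the complex plane Cremona group. Regeta, Urech and van Santen \cite{RUVS24} showed, over uncountable fields, that a Borel subgroup of $\Bir(\PP^n)$ has derived length at most $2n$, with equality only for the conjugates of $\Jonq_n(\kk)$, and that other Borel subgroups exist for all $n\ge2$. To our knowledge, no classification was known for any $n\ge3$.

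We give a classification in every dimension. Flags are replaced by \emph{towers}
\[\tau\colon\quad K_0\subset K_1\subset\ldots\subset K_m=L.\]
Here $K_i$ is the function field over $K_{i-1}$ either of a torsor under a simple torus, or of an affine space equipped with a family of directions, called a primitive web. A tower is \emph{flat} if it is the quotient of a product of split tori and affine spaces, over a finite extension of $K_0$, by a finite group acting on each factor by monomial, resp. linear, substitutions. Flat towers are ordered by two operations: adding steps at the bottom, and completing steps $\Gm$ to $\AA^1$. We let $G(\tau)$ be the connected group of symmetries of $\tau$ over $K_0$. See Definitions \ref{def:web}--\ref{def:order} for details.

We write $q(X)=0$ if every rational map from $X$ to an abelian variety is constant. This holds for all rationally connected varieties. Our main result is the following.

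\begin{thm}\label{thm:main}
Suppose that $q(X)=0$.
\begin{enumerate}
\item[$(a)$] The map $\tau\mapsto G(\tau)$ is a bijection from the maximal flat towers on $L$ onto the Borel subgroups of $\Bir(X)$. Every connected solvable subgroup is contained in one of these groups.
\item[$(b)$] Two Borel subgroups are conjugate if and only if their towers are isomorphic.
\item[$(c)$] For every Borel subgroup $\cB$ there is a finite Galois extension $M(x_1,\ldots,x_r)$ of $L$, with group $\Gamma$, such that $\cB$ is the image of the identity component of the centralizer of $\Gamma$ in $\Jonq_r(M)$.
\end{enumerate}
\end{thm}

The base $K_0$ is the field of invariants of $G(\tau)$, so $G(\tau)$ has a dense orbit exactly when $K_0=\kk$. Already in $\Bir(\PP^2)$ the Borel subgroups have moduli \cite{FH23}. The next theorem shows that moduli occur only in the presence of invariants. It can be viewed as a substitute for Borel's conjugacy theorem; see Proposition \ref{prop:finite} and Theorem \ref{thm:P3}.

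\begin{thm}\label{thm:finite}
For every $n$, the group $\Bir(\PP^n)$ has only finitely many conjugacy classes of Borel subgroups with a dense orbit. For $n=3$ there are exactly twelve.
\end{thm}

Theorem \ref{thm:P3} also lists the remaining Borel subgroups of $\Bir(\PP^3)$. Two conditions in our classification belong to birational geometry, and we do not make them explicit in general: whether the top field of a given tower is rational, and whether further steps can be added below its base.

The Lie algebra $\Lie(G)\subset\Der(L)$ of a connected group $G$ is generated by the velocities of the families in $G$. We obtain the following birational counterpart of \cite[Theorems 1.1 and 1.3]{AZ25}.

\begin{thm}\label{thm:Lie}
Suppose that $q(X)=0$, and let $n=\dim X$.
\begin{enumerate}
\item[$(a)$] The map $\cB\mapsto\Lie(\cB)$ is a $\Bir(X)$-equivariant bijection from the Borel subgroups onto the maximal elements among the Lie algebras of connected solvable subgroups.
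\item[$(b)$] $\Lie(\cB)$ is a Borel subalgebra of $\Der(L)$ if and only if $X$ is rational and $\cB=\Jonq_n(\kk)$ in suitable coordinates.
\end{enumerate}
\end{thm}

As in \cite{RUVS24} and \cite{CKRVS26}, we start from the orbits of the last derived subgroup. The main point is Proposition \ref{prop:flat}: a tower whose symmetries leave no divisor stable is flat. A flat tower has so many symmetries that it can be recovered from them.

Section \ref{sec:prelim} collects facts on connected groups of birational maps. We prove Theorem \ref{thm:main} in Section \ref{sec:towers}, Theorem \ref{thm:finite} in Section \ref{sec:small}, and Theorem \ref{thm:Lie} in Section \ref{sec:Lie}.

\section{Preliminaries}\label{sec:prelim}
All fields contain $\kk$, and a bar denotes an algebraic closure.

\subsection{Connected groups and their Lie algebras}
Let $S$ be a smooth irreducible variety, identified with its set of $\kk$-points. A map from $S$ to a field $K$ is \emph{regular} if it is locally of the form $a/b$, where $a,b\in\cO_S\otimes_\kk K$ and $b$ vanishes nowhere. A \emph{family} is a map $s\mapsto g_s\in\Aut_\kk(K)$ such that $s\mapsto g_s^{\pm1}(f)$ is regular for every $f\in K$. For $K=L$ these are the usual morphisms $S\to\Bir(X)$.

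A subgroup $G\subset\Bir(X)$ is \emph{connected} if each of its elements belongs to a family in $G$ passing through the identity. Every subgroup has a largest connected subgroup, its \emph{identity component}. The derived group of a connected group is connected. A subgroup which is closed and connected in the Zariski topology is connected in our sense, see \cite[Section 2.1]{RUVS24}, and the closure of a solvable subgroup is solvable. Hence our Borel subgroups are those of \cite{Pop17,FH23}.

\begin{lem}\label{lem:regular}
Let $\varphi\colon S\to K$ be a regular map.
\begin{enumerate}
\item[$(a)$] If $\varphi$ takes values in a subfield $K'$, then it is regular as a map to $K'$.
\item[$(b)$] If $\varphi$ takes values in a finitely generated additive subgroup, then it is constant.
\end{enumerate}
\end{lem}
\begin{proof}
Write $\varphi=a/b$ near $s_0$. For (a), choose a $K'$-linear map $\lambda\colon K\to K'$ with $\lambda(b(s_0))\ne0$. Then $\varphi=\lambda(a)/\lambda(b)$ near $s_0$.

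For (b), write $\varphi=\sum c_jw_j$, where $c_j\colon S\to\kk$ and the $w_j\in K$ are linearly independent over $\kk$. The equality $a=\sum c_jw_jb$ is a linear system for the $c_j$ with regular coefficients and a unique solution at each point. So the $c_j$ are regular functions. Their values lie in a finitely generated subgroup of $\kk$, whereas a nonconstant regular function omits only finitely many values.
\end{proof}

From now on $G$ is connected. By (b), the field $L^G$ is algebraically closed in $L$. Differentiating a family in $G$ along a tangent vector at a point where $g_s=1$, we get a derivation of $L$, called a \emph{velocity}. The velocities generate a Lie algebra $\Lie(G)$. By (a), it preserves every $G$-stable subfield of $L$.

\begin{thm}[{\cite[Theorem 3.3 and Corollary 3.9]{RUVS24}}]\label{thm:Ros}
Let $Z$ be an irreducible variety and $G\subset\Bir(Z)$ a connected subgroup.
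\begin{enumerate}
\item[$(a)$] There are a dense open set $U\subset Z$ and a morphism $\pi\colon U\to Q$ onto an affine variety, with irreducible fibres and with $\kk(Q)=\kk(Z)^G$, having the following property. Two points $z,z'\in U$ lie in the same fibre if and only if $z'=g(z)$ for some $g\in G$ which is a local isomorphism at $z$.
\item[$(b)$] If $G$ is commutative and $\kk(Z)^G=\kk$, then $G$ is an algebraic group equal to its own centralizer, and $Z$ is equivariantly birational to a $G$-torsor.
\end{enumerate}
\end{thm}

The last assertion uses Weil's regularization theorem \cite{Wei55}. In \cite{RUVS24} the group is generated by countably many families. The general case follows by applying that result to the subgroup generated by one family through the identity whose field of invariants has the least transcendence degree; this subgroup has the same invariants as $G$.

\begin{rem}\label{rem:base}
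Let $F\subset L^G$ be a subfield which is algebraically closed in $L$. A family $(g_s)_{s\in S}$ in $G$ through the identity extends to a family of $\bar F$-automorphisms of $L\otimes_F\bar F$, parametrized by a Galois stable open subset of $S_{\bar F}$ containing $S(\kk)$. These families generate a connected group $G_{\bar F}\supset G$ over $\bar F$, normalized by $\Gal(\bar F/F)$. Since $S(\kk)$ is dense in $S_{\bar F}$, every group law valid in $G$ holds in $G_{\bar F}$.
\end{rem}

\subsection{Equivariant covers and fixed lines}
A \emph{$G$-field} is a finitely generated field $K$ with an action of $G$ that sends families to families. A stable subfield of a $G$-field is a $G$-field. A \emph{$G$-cover} of $K$ is a finite extension with a compatible structure of a $G$-field. A \emph{$G$-module} over $K$ is a finite-dimensional $K$-space $V$ with a semilinear action of $G$ whose matrix coefficients are regular along families. We let $\PP(V)$ be the $K$-variety of lines in $V$. Its closed points are the Galois orbits of lines in $V\otimes\bar K$.

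\begin{lem}\label{lem:covers}
Let $K$ be a $G$-field and $V$ a $G$-module over $K$.
\begin{enumerate}
\item[$(a)$] The action of $G$ on a $G$-cover is unique. The union $K^\sharp\subset\bar K$ of all $G$-covers is a Galois extension of $K$. The group $G$ acts on it commuting with the Galois group, and $(K^\sharp)^G=\overline{K^G}$.
\item[$(b)$] A closed point of $\PP(V)$ with a finite $G$-orbit is $G$-stable. A closed point is $G$-stable if and only if the corresponding lines are defined over $K^\sharp$ and preserved by $G$.
\end{enumerate}
\end{lem}
\begin{proof}
Taking traces, we see that a finite extension with a compatible action is a $G$-cover if and only if it is a $G$-module. Suppose that a finite product of fields is a $G$-module on which $G$ acts by ring automorphisms. Its idempotents are invariant by Lemma \ref{lem:regular}(b), so its factors are $G$-covers. Applied to a tensor product, this shows that a compositum of $G$-covers is a $G$-cover.

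Two actions on a $G$-cover $K'$ differ by families with values in the finite group $\Aut(K'/K)$, so they coincide. The conjugates of a $G$-cover are $G$-covers, and uniqueness implies that $G$ commutes with the Galois group. An invariant element has an invariant minimal polynomial. Conversely, $K\otimes_{K^G}F'$ is a $G$-cover for every finite extension $F'$ of $K^G$ with the trivial action. This proves (a).

The coordinate ring of a finite $G$-stable set of closed points of $\PP(V)$ is a $G$-module, since $G$ acts on affine coordinates by fractional linear formulas with regular coefficients. Thus each of these points is stable, its residue field is a $G$-cover, and the tautological line is preserved by $G$. The converse is clear.
\end{proof}

Lines as in (b) will be called \emph{fixed}. The next lemma is a semilinear Lie--Kolchin theorem. The group $H$ in its proof is an analogue of the algebraic hull of a cocycle, cf. \cite{Zim84}.

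\begin{lem}\label{lem:line}
If $G$ is solvable, then every nonzero $G$-module $V$ has a fixed line.
\end{lem}
\begin{proof}
It suffices to find a closed point of $\PP(V)$ with a finite orbit. Let $K=\kk(B)$ and $d=\dim V$. View $V$ as a trivial bundle on $B$, and let $Z=B\times\GL_d$ be the variety of bases of its fibres. The group $G$ acts birationally on $Z$ and biregularly on the generic fibre $Z_K$, and it commutes with the right action of $\GL_d$. By Remark \ref{rem:base}, applied to $Z$ and $F=K^G$, we may assume that $K^G=\kk$.

Then $K$ and $\kk(Z)^G$ are linearly disjoint over $\kk$, because a shortest $K$-linear relation between invariants, with one coefficient equal to $1$, has invariant coefficients. So a general fibre $O$ of the map $\pi\colon U\to Q$ of Theorem \ref{thm:Ros} dominates $B$. Let $H\subset\GL_d$ be the stabilizer of its closure $\bar O$.

If $z$ and $zh$ lie in $O$, where $h\in\GL_d$, then $h\in H$. Indeed, a general point $z'=g(z)$ of $O$ satisfies $z'h\in U$ and $z'h=g(zh)$, whence $z'h\in O$.

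The group $H$ is solvable. Indeed, given $h_1,\ldots,h_r\in H$, choose $z\in O$ with all $zh_j\in O$, and write $zh_j=g_j(z)$. Then $g_j$ is a local isomorphism along $z\GL_d$ and acts there by $zh\mapsto zh_jh$. Hence $\langle h_1,\ldots,h_r\rangle$ is a quotient of a subgroup of $G$.

By the Lie--Kolchin theorem, some line $\ell\subset\kk^d$ has a finite $H$-orbit. The lines $z(\ell)$, $z\in O$, therefore sweep out a subvariety of $B\times\PP^{d-1}$ which is dominant and generically finite over $B$. It defines a closed point of $\PP(V)$. Now $O_K$ is dense in a component of the $G$-stable locally closed subset of $Z_K$ where $\pi$ is defined and takes the value $\pi(O)$. So $\bar O_K$, and hence our closed point, has a finite $G$-orbit.
\end{proof}

\subsection{Commutative groups}
Suppose that $L=K(P)$, where $P$ is a torsor under a $K$-group $A$ which is the product of a torus and a vector group. We call $\fa=\Lie(A)\subset\Der_K(L)$ a \emph{torsor structure} on $L$. If $A$ is a torus, its characters form a lattice of \emph{weights} in $\fa^*\otimes\bar K$.

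\begin{lem}\label{lem:torsor}
\begin{enumerate}
\item[$(a)$] The algebra $K[P]$ consists of the elements of $L$ on which $\fa$ acts locally finitely. Hence $\fa$ determines $K$, $P$ and $A$, and any automorphism of $L$ preserving $\fa$ acts on $P$ and on $A$.
\item[$(b)$] If $G$ preserves $\fa$, then $\fa$ and $\fa^*$ are $G$-modules. If moreover $A$ is a torus, then all weights lie in $\fa^*\otimes K^\sharp$ and are $G$-invariant.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The action on $K[P]$ is locally finite. If $f$ has a pole along a prime divisor of $P$, choose $\xi\in\fa$ not tangent to this divisor; the pole orders of the $\xi^j(f)$ are unbounded. Finally, $K$ is the kernel of $\fa$, and $A$ is the group of automorphisms of $P$ commuting with $\fa$.

(b) For $\xi\in\fa$ and $f\in L$, the map $s\mapsto g_s\xi g_s^{-1}(f)$ is regular. A $K$-basis of $\fa$ is linearly independent over $L$, so the first claim follows from Lemma \ref{lem:regular}(a). Let $A$ be a torus and $\Delta$ the Galois group of its splitting field. To a weight $\chi$ attach the polynomial $\prod_{\gamma\in\Delta}(t-\gamma\chi)\in\mathrm{Sym}(\fa^*)[t]$. These polynomials are permuted by $G$ and lie in a finitely generated additive group. By Lemma \ref{lem:regular}(b), each of them is invariant. Thus $\Delta\chi$ is a $G$-stable closed point of $\fa^*$, and we conclude as in Lemma \ref{lem:covers}(b).
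\end{proof}

\begin{lem}[cf. {\cite[Section 3]{RUVS24}}]\label{lem:comm}
Let $q(X)=0$, and let $N\subset\Bir(X)$ be connected and commutative. Then there is a torsor structure $\fa$ over $K=L^N$ such that $N$ is a dense subgroup of $A(K)$. It is preserved by the normalizer of $N$.
\end{lem}
\begin{proof}
By Remark \ref{rem:base} and Theorem \ref{thm:Ros}(b), $L\otimes_K\bar K$ is the function field of a torsor under the algebraic group $N_{\bar K}$. The Galois group normalizes $N_{\bar K}$, hence acts biregularly on this torsor. By descent, $L=K(P)$ for a torsor $P$ under a connected commutative $K$-group $A$. The subgroup $N\subset A(K)$ is dense, since $L^N=K$.

Suppose that $A$ has a nonzero abelian variety $A'$ as a quotient. Some family in $N$ yields a nonconstant rational map $S_K\dashrightarrow A'$. It gives a nonzero homomorphism $J_K\to A'$, where $J$ is the Albanese variety of a smooth completion of $S$. By Poincar\'e reducibility, there is a nonzero homomorphism $A\to J_K$. The induced $J_K$-torsor has finite order, so there is a nonconstant morphism $P\to J_K$. This is a nonconstant rational map $X\dashrightarrow J$, a contradiction.

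Thus $A$ is affine, hence the product of a torus and a vector group. The normalizer of $N$ preserves $K$ and $K[P]$, the latter being the sum of the finite-dimensional $N$-stable $K$-subspaces of $L$. It therefore normalizes the closure $A$ of $N$.
\end{proof}

\section{Correspondence ``Borel subgroups $\leftrightsquigarrow$ flat towers''}\label{sec:towers}

\subsection{Towers}
\begin{defi}\label{def:web}
Let $F\subset K$ be fields and $V$ a finite-dimensional $K$-space. A \emph{web} in $V$ with constants $F$ is a Galois stable set $\cS$ of lines in $V\otimes\bar K$ of the following form. There are nonzero $\bar F$-subspaces $W_1,\ldots,W_r$ with
\[V\otimes_K\bar K=\bigoplus_{\sigma=1}^rW_\sigma\otimes_{\bar F}\bar K,\]
and $\cS$ consists of the lines spanned by the nonzero vectors of $W_1\cup\ldots\cup W_r$.

For a set of lines $\Sigma$, let $E(\Sigma)$ be the algebra of endomorphisms of $V\otimes\bar K$ mapping each of these lines into itself. So $E(\cS)\simeq\bar K^r$ acts by a scalar on each summand. The web is \emph{primitive} if $E(\Sigma)=E(\cS)$ for every Galois orbit $\Sigma\subset\cS$.
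\end{defi}

The lines spanned by the vectors of a basis of $W_\sigma$ and by their sum form a \emph{frame}. A frame determines $W_\sigma$ up to a factor from $\bar K^*$. In particular, so does $\cS$, and we are free to rescale the $W_\sigma$.

In a primitive web every Galois orbit $\Sigma$ spans $V\otimes\bar K$, since otherwise $E(\Sigma)$ would contain a nonzero nilpotent. Hence the Galois group permutes the summands transitively, and the $K$-rational elements of $E(\cS)$ form a field $E$ of degree $r$ over $K$. The simplest example is $V=E$ with its $r$ eigenlines. A one-dimensional space has a unique web.

\begin{defi}\label{def:tower}
A \emph{tower} $\tau$ on $L$ is a chain of fields $K_0\subset\ldots\subset K_m=L$, $m\ge0$, together with nonzero torsor structures $\fa_i=\Lie(A_i)$ on $K_i=K_{i-1}(P_i)$, called \emph{steps}. Each step is of one of two kinds:
\begin{itemize}
\item \emph{toric}: $A_i$ is a simple torus, that is, it has no proper nontrivial $K_{i-1}$-subtorus;
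\item \emph{affine}: $A_i$ is a vector group, and $\fa_i^*$ is equipped with a primitive web $\cS_i$ with constants $K_0$. We denote the associated field by $E_i$.
\end{itemize}
We let $G(\tau)$ be the identity component of the group of $K_0$-automorphisms of $L$ that preserve every $K_i$, every $\fa_i$, and every Galois orbit contained in some $\cS_i$. An \emph{isomorphism} of towers is a $\kk$-isomorphism of their top fields matching the $K_i$, $\fa_i$ and $\cS_i$.
\end{defi}

\begin{defi}\label{def:flat}
A \emph{flat model} of $\tau$ is a finite Galois extension $\tL=M(x_1,\ldots,x_m)$ of $L$, with group $\Gamma$, where the $x_i=(x_{ij})_j$ are blocks of independent variables over $M$, such that the following hold.
\begin{enumerate}
\item[(F1)] For $0\le i\le m$, the field $\tK_i=M(x_1,\ldots,x_i)$ is the algebraic closure of $K_i$ in $\tL$.
\item[(F2)] The space $\fa_i\otimes\tK_{i-1}\subset\Der(\tK_i)$ is spanned by the $x_{ij}\p/\p x_{ij}$ for a toric step, and by the $\p/\p x_{ij}$ for an affine step. In the latter case $x_i$ is divided into sub-blocks whose differentials span the spaces $W_\sigma$ of the web.
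\item[(F3)] Every $\gamma\in\Gamma$ sends $x_{ij}$ to a Laurent monomial in $x_i$ with coefficient in $M$ for a toric step, and to an $M$-linear form in $x_i$ for an affine step.
\end{enumerate}
A tower admitting a flat model is called \emph{flat}.
\end{defi}

\begin{defi}\label{def:order}
Let $\tau$ and $\tau'$ be towers on $L$, of lengths $m\le m'$. We write $\tau\preceq\tau'$ if $K_{m-j}=K'_{m'-j}$ for $0\le j\le m$, and each step of $\tau$ is related to the corresponding step of $\tau'$ in one of two ways:
\begin{itemize}
\item $\fa=\fa'$, and $\cS'\subset\cS$ if these steps are affine;
\item $P'=\AA^1$, and $P\simeq\Gm$ is the complement of a rational point of $P'$.
\end{itemize}
In the second case we say that the step is \emph{filled} in $\tau'$. A flat tower is \emph{maximal} if it is maximal among the flat towers on $L$ for this partial order.
\end{defi}

\begin{exas}\label{exas}
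1. A tower with one step is flat; take for $M$ a sufficiently large Galois extension of $K_0$.

2. The \emph{standard tower} $\kk\subset\kk(x_1)\subset\ldots\subset\kk(x_1,\ldots,x_n)$, whose steps are affine lines, is flat. Its group is $\Jonq_n(\kk)$.

3. Flat towers are built from finite groups as follows. Let $\Gamma$ act on $M(x_1,\ldots,x_m)$ as in (F3), preserving $M$ and permuting the spans of the sub-blocks. Suppose that the elements trivial on $\tK_{i-1}$ act diagonally on a toric block $x_i$ and trivially on an affine one. By Galois descent, the fields $\tK_i^\Gamma$ form a chain of torsor structures. It is a flat tower as soon as the tori are simple and the webs are primitive.

For instance, the involution $(x_1,x_2)\mapsto(-x_1,x_2^{-1})$ gives the tower $\kk\subset\kk(t)\subset\kk(t,u,v)$ with $u^2-tv^2=1$. On the compact torus in $(\mathbb C^*)^2$, this involution defines the flat Klein bottle. This explains our terminology.
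\end{exas}

\subsection{A flatness criterion}
By a \emph{divisor} on $P_i$ we mean a nonempty closed $K_{i-1}$-subvariety of pure codimension one.

\begin{lem}\label{lem:large}
Let $\tau$ be flat. Then every $\xi\in\fa_i$ is the restriction to $K_i$ of a velocity of $G(\tau)$. For an affine step, every element of $E_i$ is induced on $\fa_i^*$ by a velocity vanishing on $K_{i-1}$. Moreover, no $P_i$ has a $G(\tau)$-stable divisor, and $L^{G(\tau)}=K_0$.
\end{lem}
\begin{proof}
Consider the automorphisms of $\tL$ fixing $M$ and all blocks other than $x_i$, and given by $x_{ij}\mapsto a_jx_{ij}$ with $a_j\in\tK_{i-1}^*$. For an affine step we require that $a_j$ depend only on the sub-block, and we also consider the translations $x_{ij}\mapsto x_{ij}+b_j$ with $b_j\in\tK_{i-1}$. Each of these groups is commutative, and is normalized by $\Gamma$ due to (F3). Its elements commuting with $\Gamma$ act on $L$, and by (F1) and (F2) they preserve all the data in Definition \ref{def:tower}.

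The element $\xi$, or the given element of $E_i$, defines a $\Gamma$-invariant vector field $\delta$ of the form $\sum c_jx_{ij}\p/\p x_{ij}$ or $\sum c_j\p/\p x_{ij}$. It is the velocity of the family $h_t$ given by $a_j=1+tc_j$, resp. $b_j=tc_j$, where $t$ runs over a neighbourhood of $0\in\AA^1$. The family $\prod_{\gamma\in\Gamma}\gamma h_t\gamma^{-1}$ lies in $G(\tau)$ and has velocity $|\Gamma|\delta$. This proves the first two claims.

The families obtained from the $\xi\in\fa_i$ act on $K_i$ through $A_i(K_{i-1})$. They generate a dense subgroup, as their tangent vectors fill $\fa_i$. The last two claims follow.
\end{proof}

The next proposition provides a converse. Its first step is in the spirit of the theory of loop torsors, cf. \cite{GP13}.

\begin{prop}\label{prop:flat}
Let $\tau$ be a tower, and let $G\subset G(\tau)$ be a connected subgroup such that no $P_i$ has a $G$-stable divisor.
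\begin{enumerate}
\item[$(a)$] There is a Galois $G$-cover of $L$ on which $G$ acts as a subgroup of a de Jonqui\`eres group over a finite extension of $K_0$. In particular, $G$ is solvable.
\item[$(b)$] The tower $\tau$ is flat.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: a triangularizing cover.} For a toric step take the splitting field of $A_i$. For an affine step take the Galois closure of the field of definition of one frame in each summand. These are $G$-covers of $K_{i-1}$ by Lemmas \ref{lem:torsor}(b) and \ref{lem:covers}. Let $\tL$ be their compositum with $L$, and $\Gamma=\Gal(\tL/L)$. The group $G$ acts on $\tL$ and commutes with $\Gamma$. Let $\tK_i$ be the algebraic closure of $K_i$ in $\tL$, and $\tP_i$ the normalization of $P_i$ in $\tK_i$. It is a geometrically integral $\tK_{i-1}$-variety. The branch locus of $\tP_i\to P_i$ is $G$-stable. By purity it is empty.

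For an affine step it follows that $\tP_i=P_i\otimes\tK_{i-1}$. Let $y_i=(y_{ij})_j$ be affine coordinates on $P_i$; they are $\Gamma$-invariant. By the choice of $\tL$, there are $\tK_{i-1}$-linear forms $u_{ij}$ in $y_i$ whose differentials give bases of the suitably rescaled $W_\sigma$. Since the lines of the web are fixed, $g(u_{ij})\in\tK_{i-1}^*u_{ij}+\tK_{i-1}$ for $g\in G$.

For a toric step, the cover is geometrically an isogeny of tori. So $\cO(\tP_i)$ is geometrically a sum of one-dimensional $\fa_i$-weight spaces, and their weights form a lattice commensurable with the weight lattice of $A_i$. These weights are defined over $\tK_{i-1}$ and $G$-invariant. Hence the weight spaces are defined over $\tK_{i-1}$ and $G$-stable. Choosing weight vectors $x_{ij}$ for a basis of the lattice, we get
\[\cO(\tP_i)=\tK_{i-1}[x_i^{\pm1}],\qquad g(x_{ij})\in\tK_{i-1}^*x_{ij}\quad\text{for }g\in G.\]
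As $G$ acts trivially on $\tK_0$, this proves (a).

\smallskip
\emph{Step 2: making $\Gamma$ monomial.} Let $\cU_j$ be the multiplicative group generated by $\tK_j^*$ and the toric blocks $x_l$ with $l>j$. We show by descending induction on $j$ that $\cU_j$ becomes $\Gamma$-stable after multiplying the variables of each $x_l$ by elements of $\tK_{l-1}^*$. This is clear for $j=m$. Suppose that $\cU_j$ is stable, where $j\ge1$.

For a prime divisor $D$ of $\tP_j$, consider the Gauss extension of $\ord_D$ to $\tL=\tK_j(x_l,y_l\mid l>j)$. The group $\Gamma$ fixes the $y_l$ and sends the toric variables to monomials with coefficients in $\tK_j^*$. Let $\Xi$ be a finite $\Gamma$-stable set of prime divisors containing the zeros and poles of all these coefficients. Then $\Gamma$ permutes the Gauss valuations attached to the $D\notin\Xi$.

Call $D$ \emph{good} if $\ord_D$ extends to a $\ZZ$-valued valuation of $\tL$ invariant under the stabilizer of $D$ in $\Gamma$. All $D\notin\Xi$ are good. Since $G$ commutes with $\Gamma$, it permutes the finitely many $D$ which are not good. Their image in $P_j$ would be a $G$-stable divisor. Thus every $D$ is good.

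We can therefore choose $\ZZ$-valued extensions $v_D$ of all the $\ord_D$ in a $\Gamma$-equivariant way, taking the Gauss valuation for $D\notin\Xi$. The homomorphism
\[\rho\colon\cU_j\to\Div(\tP_j),\qquad f\mapsto\sum_Dv_D(f)D,\]
is well defined and $\Gamma$-equivariant. Its restriction to $\tK_j^*$ is onto, because $\tP_j$ is factorial. Multiply the toric variables of the blocks $l>j$ by elements of $\tK_j^*$ so that they lie in $\ker\rho$. Then $\ker\rho$ is generated by these variables and by $\cO(\tP_j)^*$. So $\cU_{j-1}=\ker\rho$ is $\Gamma$-stable, which completes the induction.

We obtain a $\Gamma$-lattice $\Lambda=\cU_0/\tK_0^*$. The toric blocks $x_l$ with $l\le i$ generate a $\Gamma$-stable sublattice $\Lambda_i$.

\smallskip
\emph{Step 3: the affine blocks.} Let the $i$th step be affine, and let $U_\sigma$ be the $\tK_0$-span of the $u_{ij}$ belonging to $W_\sigma$. The web is Galois stable, and a frame determines $U_\sigma$ up to a factor. So $\gamma U_\sigma=c_\gamma U_{\gamma\sigma}$ for some $c_\gamma\in\tK_{i-1}^*$. Fix $\sigma$, with stabilizer $\Gamma_\sigma$. Then $(c_\gamma)$ is a $1$-cocycle of $\Gamma_\sigma$ with values in $\tK_{i-1}^*/\tK_0^*$. By Step 2, the factorial ring $R=\tK_0[x_l^{\pm1},y_l\mid l<i]$ is $\Gamma$-stable, and we have an exact sequence
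\[0\to\Lambda_{i-1}\to\tK_{i-1}^*/\tK_0^*\to\Div(\Spec R)\to0.\]
The last term is a permutation module, so its first cohomology vanishes. After rescaling $U_\sigma$, the cocycle takes values in $\Lambda_{i-1}$. It is then the coboundary of an element of $|\Gamma|^{-1}\Lambda_{i-1}$.

\smallskip
\emph{Step 4: separating the blocks.} Let $\bar\cU\subset\bar L^*$ consist of the elements having a positive power in $\bar K_0^*\,\cU_0$. Then $\bar\cU/\bar K_0^*=\Lambda\otimes\QQ$, and $\Gal(\bar L/L)$ acts on this space through $\Gamma$. Averaging integral projections $\Lambda_i\to\Lambda_{i-1}$ over $\Gamma$, we find $\Gamma$-stable complements $Q_i$ of $\Lambda_{i-1}\otimes\QQ$ in $\Lambda_i\otimes\QQ$. Let $\Lambda'_i$ be the projection of $|\Gamma|^{-1}\Lambda$ to $Q_i$. Then
\begin{equation}\label{eq:index}
|\Gamma|^{-1}\Lambda\subset\bigoplus_i\Lambda_i'\subset|\Gamma|^{-m-1}\Lambda.
\end{equation}
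For a toric step, let $x'_i\subset\bar\cU$ be a lift of a basis of $\Lambda'_i$. For an affine step, Step 3 allows us to multiply $U_\sigma$ by a monomial in the toric blocks $x'_l$, $l<i$, so that $\bar K_0U_\sigma$ becomes stable under the stabilizer of $\sigma$ in $\Gal(\bar L/L)$. Let $x'_i$ consist of bases of this space and of its Galois conjugates.

The group $\Gal(\bar L/L)$ acts on the blocks $x'_i$ as in (F3), with finitely many coefficients from $\bar K_0$. For a sufficiently large finite Galois extension $M$ of $K_0$, the field $M(x'_1,\ldots,x'_i)$ is thus Galois stable and is a finite extension of $\tK_i$. This gives (F1) and (F3). A toric block $x'_i$ consists of $\fa_i$-weight vectors whose weights form a basis. An affine block $x'_i$ differs from $(u_{ij})_j$, on each sub-block, by a factor from $M(x'_1,\ldots,x'_{i-1})$ and a matrix over $M$. This gives (F2).
\end{proof}

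By Lemma \ref{lem:large} and Proposition \ref{prop:flat}(a), the group $G(\tau)$ of a flat tower is solvable. We now show that there are enough such groups.

\begin{prop}\label{prop:exist}
Let $q(X)=0$. Every connected solvable subgroup $G\subset\Bir(X)$ is contained in $G(\tau)$ for some flat tower $\tau$ with base $F=L^G$.
\end{prop}
\begin{proof}
We construct the steps from the top, so that no $P_i$ has a $G$-stable divisor. The resulting tower is flat by Proposition \ref{prop:flat}. The condition $q=0$ passes to subfields, so by induction on the transcendence degree it suffices to construct the top step when $G\ne1$.

Consider the nonzero $G$-stable torsor structures $(K,A,P)$ with $F\subset K$ for which $P$ has no $G$-stable divisor. Lemma \ref{lem:comm}, applied to the last nontrivial derived subgroup of $G$, provides one. Choose one of the least dimension. If $A'\subset A$ is a nontrivial connected $G$-stable subgroup, then the generic fibre of $P\to P/A'$ is another such structure, since the closure in $P$ of a stable divisor of this fibre would be stable. Hence $A'=A$. In particular, $A$ is a torus or a vector group. In the first case all subtori are $G$-stable by Lemma \ref{lem:torsor}(b), so $A$ is simple.

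In the second case $V=\fa^*$ is an irreducible $G$-module, and we need a primitive web of fixed lines. By Lemma \ref{lem:line}, there are Galois orbits $\Sigma$ of fixed lines. Choose one with $\dim E(\Sigma)$ maximal. By irreducibility it spans $V\otimes\bar K$. Let $(e_j)$ be a basis of $V\otimes K^\sharp$ spanning lines of $\Sigma$, so that $g(e_j)=c_j(g)e_j$. Join $j$ and $l$ by an edge if some line of $\Sigma$ has nonzero $j$th and $l$th coordinates. Then $E(\Sigma)$ consists of the diagonal matrices constant on the connected components of this graph.

If $v=\sum v_le_l$ spans a fixed line and $v_j=1$, then $g(v_le_l)=c_j(g)v_le_l$ for all $l$. Rescaling the $e_j$ along a spanning forest, we may thus assume that $c_j$ depends only on the component of $j$. Let $W_\sigma$ be the $\bar F$-span of the $e_j$ in a component $\sigma$. By Lemma \ref{lem:covers}(a), a line in $W_\sigma\otimes\bar K$ is fixed if and only if it is spanned by a vector of $W_\sigma$. So the fixed lines contained in the eigenspaces of $E(\Sigma)$ form a web $\cS$, with $E(\cS)=E(\Sigma)$. For any Galois orbit $\Sigma'\subset\cS$ we have $E(\Sigma')\supset E(\cS)$, and equality holds by the choice of $\Sigma$. Thus $\cS$ is primitive.
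\end{proof}

\subsection{Comparison of towers}
Set $\fg(\tau)=\Lie(G(\tau))$. Differentiating the conditions of Definition \ref{def:tower}, we see that $\fg(\tau)$ preserves each $K_i$, normalizes $\fa_i\subset\Der(K_i)$, and preserves every line of $\cS_i$. Here derivations are extended to algebraic closures. If $\tau$ is flat, then $\fg(\tau)$ spans $\Der_{K_0}(L)$ over $L$ by Lemma \ref{lem:large}, so its kernel in $\bar L$ is $\bar K_0$.

\begin{lem}\label{lem:irred}
For an affine step of a flat tower $\tau$, every $\fg(\tau)$-stable subspace of $\fa_i^*\otimes\bar K_{i-1}$ is spanned by lines of $\cS_i$. Consequently, $\fa_i$ has no proper nonzero $\fg(\tau)$-stable $K_{i-1}$-subspace.
\end{lem}
\begin{proof}
By Lemma \ref{lem:large}, the subspace is $E_i$-stable. So it is the sum of its intersections with the summands, and we may assume that it lies in $W_\sigma\otimes\bar K_{i-1}$. Every $\delta\in\fg(\tau)$ preserves a frame, hence multiplies all vectors of a basis of $W_\sigma$ by the same factor. Write the subspace in reduced echelon form with respect to this basis. The entries are killed by $\fg(\tau)$, so they lie in $\bar K_0$. This proves the first claim. The second follows because every Galois orbit in $\cS_i$ spans the whole space.
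\end{proof}

\begin{thm}\label{thm:compare}
For flat towers $\tau$ and $\tau'$ on $L$, the following are equivalent:
\[\mathrm{(i)}\ \ \tau\preceq\tau';\qquad\mathrm{(ii)}\ \ G(\tau)\subset G(\tau');\qquad\mathrm{(iii)}\ \ \fg(\tau)\subset\fg(\tau').\]
\end{thm}
\begin{proof}
Assume (i). The group $G(\tau)$ acts trivially on the steps of $\tau'$ below $K_0$. On a step $\Gm$ over $K$ it fixes the weights, so it multiplies the coordinate by elements of $K^*$ and preserves the filled step. This gives (ii). Clearly (ii) implies (iii).

Assume (iii). We compare the steps starting from the top. Suppose that $K_i=K'_{i'}$, where $i\ge1$. Then $i'\ge1$, because $\fg(\tau)$ acts nontrivially on $K_i$. Put $K=K_{i-1}$ and $K'=K'_{i'-1}$, and drop the indices from the other data of these two steps. By Lemma \ref{lem:large}, every element of $\fa$ is induced by $\fg(\tau')$. So it preserves $K'$ and normalizes $\fa'$.

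We first show that $K'\subset K$. Otherwise $\xi(f)\ne0$ for some $\xi\in\fa$ and $f\in K'$. Since $c\,\xi(f)\in K'$ for all $c\in K$, we get $K\subsetneq K'$. Then $\Der_{K'}(K_i)$ is a proper nonzero subspace of $\Der_K(K_i)=K_i\otimes_K\fa$, stable under brackets with $\fa$. Using echelon form, we see that it equals $K_i\otimes_K\fb$ for a proper nonzero subspace $\fb\subset\fa$. This subspace is $\fg(\tau)$-stable. For an affine step, this contradicts Lemma \ref{lem:irred}. For a toric step, the stabilizer of $f$ in $A$ is a proper subgroup whose Lie algebra contains $\fb$. This contradicts the simplicity of $A$.

Thus $\fa$ lies in the normalizer of $\fa'$ in $\Der_{K'}(K_i)$. In a basis of $\fa'$, an element of this normalizer has coefficients $f_j$ with $\fa'(f_j)\subset K'$. By Lemma \ref{lem:torsor}(a), $f_j\in K'[P']$. Hence $f_j\in K'$ if the step of $\tau'$ is toric, and $\deg f_j\le1$ if it is affine. The normalizer is therefore finite-dimensional over $K'$. As it contains the nonzero $K$-space $\fa$, the extension $K/K'$ is finite. So $K=K'$, and $\fa$, $\fa'$ have the same dimension $d$.

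If $\fa=\fa'$, the two steps are of the same kind. In the affine case the lines of $\cS'$ are $\fg(\tau)$-stable, so $\cS'\subset\cS$ by Lemma \ref{lem:irred}.

Suppose that $\fa\ne\fa'$. Then the step of $\tau'$ is affine, and $\fa$ consists of affine vector fields on $P'$. They preserve the lines of $\cS'$, so their linear parts lie in the field $E'$. One of them has a nonzero, hence invertible, linear part. It vanishes at a unique point $p\in P'(K)$. Since $\fa$ is commutative, all its elements vanish at $p$. Thus $\fa$ embeds in $E'$, and $[E':K]\le d$ forces $\fa=E'$. So $\fa$ is the torsor structure given by the open orbit in $P'$ of the Weil restriction $R_{E'/K}\Gm$. This torus is simple only if $d=1$, and then $P=P'\setminus\{p\}$.

Continuing downwards, we obtain (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The groups $G(\tau)$ with $\tau$ flat are connected and solvable. By Proposition \ref{prop:exist}, every connected solvable subgroup lies in one of them. By Theorem \ref{thm:compare}, the map $\tau\mapsto G(\tau)$ is an embedding of ordered sets. So it identifies the maximal flat towers with the Borel subgroups.

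If $\cS'\subset\cS$ are primitive webs with the same constants, then $E(\cS')=E(\Sigma)=E(\cS)$ for any Galois orbit $\Sigma\subset\cS'$. The two webs have the same summands and common frames, so they coincide. Hence a strict inequality of towers adds or fills a step, and ascending chains of towers are finite. This completes the proof of (a). The bijection is $\Bir(X)$-equivariant, whence (b).

By Lemma \ref{lem:large} and Proposition \ref{prop:flat}(a), a Borel subgroup $\cB$ lifts to a connected subgroup of some $\Jonq_r(M)$ commuting with the Galois group $\Gamma$. The identity component of the centralizer of $\Gamma$ induces on $L$ a connected solvable group containing $\cB$. By maximality it equals $\cB$. This proves (c).
\end{proof}

\section{Borel subgroups of $\Bir(\PP^n)$}\label{sec:small}
By Theorem \ref{thm:main}, the conjugacy classes of Borel subgroups of $\Bir(\PP^n)$ correspond to the isomorphism classes of maximal flat towers whose top field is rational of dimension $n$.

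\subsection{The case of a dense orbit}
\begin{prop}\label{prop:finite}
For every $n$ there are only finitely many isomorphism classes of flat towers with base $\kk$ and top field of transcendence degree $n$.
\end{prop}
\begin{proof}
We bound, in terms of $n$, the degree of the flat model constructed in Proposition \ref{prop:flat} for $G=G(\tau)$. The splitting field of a torus of dimension at most $n$ has bounded degree by Minkowski's theorem.

Consider an affine step. The stabilizer of a summand in the Galois group acts on $\PP(W_\sigma)$ through a finite group $H$ of projective transformations over $\kk$. There is no nontrivial direct sum decomposition of $W_\sigma$ whose terms are permuted by $H$. Otherwise the Galois orbit $\Sigma$ of a line in one term would satisfy $E(\Sigma)\ne E(\cS)$. Hence all abelian normal subgroups of the preimage of $H$ in $\SL(W_\sigma)$ are scalar. By Jordan's theorem, $|H|$ is bounded. There are at most $n$ summands, so the Galois group acts on $\cS$ through a group of bounded order.

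Thus the cover of Step 1 has bounded degree. By \eqref{eq:index}, so does the flat model of Step 4. A tower is recovered from the action of the Galois group $\Gamma$ of this model on its blocks. For a given $\Gamma$, there are finitely many lattices of rank at most $n$, by the Jordan--Zassenhaus theorem. Up to rescaling the variables, the monomial actions with a given lattice are classified by the finite group $H^1(\Gamma,T(\kk))$, where $T$ is the corresponding torus. An affine block, together with its sub-blocks, is given by a subgroup of $\Gamma$ and a representation of it of dimension at most $n$. This leaves finitely many possibilities.
\end{proof}

\subsection{The case of the plane}
\begin{nota}
For $a,c\in K^*$, let $[a,c]$ denote the toric step $u^2-av^2=c$ over $K$, and put $[a]=[a,1]$. Every one-dimensional toric step is of this form. Up to $K$-isomorphism, it is classified by $a$ modulo squares and by the quaternion class $(a,c)\in\Br(K)$. It is $\Gm$ if and only if $a$ is a square. We list the steps of a tower from the bottom up.

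Put $F=\kk(t)$. By Tsen's theorem, $F$ has cohomological dimension one. So $\Br(F)=0$, and all torsors under $F$-tori are trivial.
\end{nota}

Over the base $\kk$, the lowest step of a tower is $\AA^1$ or $\Gm$. So a tower of dimension two over $\kk$ has two steps, the upper one being $\AA^1$ or $[f]$. In a flat tower, $F(\sqrt f)/F$ is unramified over $P_1$ by Lemma \ref{lem:large}. The maximal ones are therefore $(\AA^1,\AA^1)$ and $(\Gm,[t])$. It follows that a single step over $F$ is maximal if and only if it is $[f]$, where $F(\sqrt f)/F$ has more than two branch points. We recover the classification of \cite{FH23}.

\subsection{The case of $\PP^3$}
Let $f,g,h$ denote elements of $F^*/F^{*2}$. The step $[g]$ over $F$ is a torus $T_g$. Let $z\in F(T_g)$ be a function whose square root defines the squaring isogeny $T_g\to T_g$. Consider the following towers over $F$.
\begin{center}
\begin{tabular}{c|l|l}
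type&steps&parameters\\ \hline
O&$\AA^1$, $\AA^1$&\\
I&$[g]$, $\AA^1$&$g\ne1$\\
II&$\AA^1$, $[f]$&$f\ne1$\\
III&$[g]$, $[f]$&$f\ne1$, $g\ne1$\\
IV&$[g]$, $[f,z]$&$f\ne1$, $f\ne g$\\
V&$[g]$, $[z,h]$&$h$ taken modulo $g$\\
VI&the affine step $R_{F(\sqrt f)/F}\AA^1$ with its two eigenlines&$f\ne1$\\
VII&a simple two-dimensional torus $T$&$T$
\end{tabular}
\end{center}
To each of them we attach a Galois extension $\widetilde F$ of $F$. It is the splitting field of $T$ in type VII, and is generated by the square roots of the parameters in the other types.

\begin{lem}\label{lem:two}
The table lists without repetition, up to $F$-isomorphism, the flat towers of relative dimension two with base $F$ that are maximal among the flat towers with this base. Their top fields are rational over $F$.
\end{lem}
\begin{proof}
A single toric step is of type VII. For a single affine step, a web with one summand contains all lines, including rational ones, so it is not primitive. Two summands give type VI. Both types are flat by Examples \ref{exas}.

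Consider a flat tower with two steps. The lower one is $\AA^1$ or $[g]$. If the upper one is $[a,c]$, then the classes $a$ and $(a,c)$ are unramified on $P_1$, because their ramification divisors are $G(\tau)$-stable. We use Faddeev's exact sequence for the Brauer group of a rational function field, see \cite[Section 6.4]{GS06}. For $P_1=\AA^1$ it shows that the upper step is $[f]$.

Let $P_1=T_g=\PP^1\setminus D$, where $\cO(D)=F[w]/(w^2-g)$. The residue along $D$ identifies the unramified Brauer classes killed by $2$ with the kernel of the norm $\cO(D)^*/\cO(D)^{*2}\to F^*/F^{*2}$. This kernel is the image of $F^*$, and $z$ has odd order along $D$. So these classes are the $(z,h)$, where $h$ is determined modulo $g$.

The unramified square classes are $a=f$ and $a=fz$. If $a=f$, then $(z,h)$ must be split by $\sqrt f$, so $h\in\langle f,g\rangle$. We get the steps $[f]$ and $[f,z]$, which are distinct if and only if $f\ne1,g$. If $a=fz$, a translation of $T_g$ reduces us to $a=z$, because the connecting map $T_g(F)\to F^*/F^{*2}$ is onto. We get $[z,h]$.

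All these towers, and those with upper step $\AA^1$, are flat by Proposition \ref{prop:flat}. Indeed, the group of the upper step alone leaves no divisor of $P_2$ stable. The translations of $P_1=\AA^1$ clearly lift. The translations of $T_g$ by squares lift to the isogeny, so they multiply $z$ by squares and lift in families to the tower.

An upper step $\Gm$ can be filled, and so can a lower step $\Gm$ below $\AA^1$ or $[f]$. This leaves types O--V. For $g=1$, the lower step in types IV and V cannot be filled, as $(a,c)$, resp. $a$, ramifies at both points of $D$.

In types IV and V the top field is that of a conic bundle over $\PP^1_F$ with a rational point and at most two singular geometric fibres. Such a surface is $F$-rational \cite{Isk96}. So are all two-dimensional tori \cite{Vos98}. The other cases are clear.
\end{proof}

\begin{thm}\label{thm:P3}
Up to conjugacy, the Borel subgroups of $\Bir(\PP^3)$ are the groups $G(\tau)$ for the following towers.
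\begin{enumerate}
\item[$(a)$] Twelve pairwise non-isomorphic towers with base $\kk$. Two of them consist of the step $\AA^1$, with coordinate $t$, followed by
\[\mathrm O\qquad\text{or}\qquad\mathrm V_{g=h=1}.\]
The other ten consist of the step $\Gm$, with coordinate $t$, followed by one of
\[\mathrm I_{g=t},\quad\mathrm{II}_{f=t},\quad\mathrm{III}_{f=g=t},\quad\mathrm{IV}_{f=t,\,g=1},\quad\mathrm V_{g=1,\,h=t},\quad\mathrm V_{g=t,\,h=1},\quad\mathrm{VI}_{f=t},\]
or by the tower of type $\mathrm{VII}$ with $\widetilde F=\kk(t^{1/N})$, where $N=3$, $4$ or $6$.
\item[$(b)$] The towers $\mathrm I$--$\mathrm{VII}$ with base $\kk(t)$ for which $\widetilde F/F$ has at least three branch points. Two of them give conjugate groups if and only if they have the same type and their parameters correspond under an automorphism of $\kk(t)$.
\item[$(c)$] The steps $[a,c]$ over $\kk(s,t)$, with $a$ not a square, whose function field is rational and which are not isomorphic to the upper step of a tower of type $\mathrm{II}$--$\mathrm V$. Two of them give conjugate groups if and only if the square classes $a$ and the Brauer classes $(a,c)$ correspond under an automorphism of $\kk(s,t)$.
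\end{enumerate}
\end{thm}
\begin{proof}
Let $\tau$ be a maximal flat tower on $\kk(\PP^3)$. It has at least one step, and its base is rational by the theorems of L\"uroth and Castelnuovo.

Suppose that $K_0=\kk$. Then $K_1=F$ and $P_1$ is $\AA^1$ or $\Gm$. All $G(\tau)$-covers of $F$ are unramified over $P_1$, hence cyclic. A cyclic group has a fixed point on $\PP^1$, so a primitive web in a two-dimensional affine step over $F$ must have two summands. Therefore the steps above $F$ form a tower $\tau_F$ with base $F$. It is flat, as one sees by taking $M=\tK_1$ in a flat model. These remarks apply to any flat tower of dimension three with base $\kk$.

If some steps of $\tau_F$ could be filled to give a flat tower $\tau'_F$, the same filling of $\tau$ would be flat by Proposition \ref{prop:flat}, since its group contains $G(\tau)$ and $G(\tau'_F)$. So $\tau_F$ occurs in the table. The extension $\widetilde F/F$ is canonically attached to $\tau_F$. Its branch locus is $G(\tau)$-stable, hence disjoint from $P_1$.

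If $\widetilde F=F$, then $\tau_F$ is $\mathrm O$ or $\mathrm V_{g=h=1}$. These towers are defined over $\kk$, so all affine transformations of $t$ lift, and maximality forces $P_1=\AA^1$. Otherwise $P_1=\Gm$ and $\widetilde F=\kk(t^{1/N})$ with $N\ge2$. In types I--VI all parameters then lie in $\{1,t\}$, which gives the seven listed cases. In type VII the monodromy is an element of finite order of $\GL_2(\ZZ)$ without rational eigenvectors. It has order $3$, $4$ or $6$, and each of these orders gives a single conjugacy class.

Conversely, the twelve towers are flat by Proposition \ref{prop:flat}, because the translations of $t$, resp. the maps $t\mapsto\lambda^Nt$, lift in families. No step above $F$ can be filled by Lemma \ref{lem:two}. A lowest step $\Gm$ cannot be filled, as $\widetilde F$ ramifies at $0$ and $\infty$. So these towers are maximal. They are pairwise non-isomorphic by Lemma \ref{lem:two}.

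Suppose that $K_0=F$. Then $\tau$ occurs in the table. By the above, a tower from the table is not maximal if and only if it is of the form $\tau'_F$ for a flat tower $\tau'$ with base $\kk$. This happens exactly when $\widetilde F/F$ has at most two branch points.

Finally, suppose that $K_0=\kk(s,t)$. The steps $\AA^1$ and $\Gm$ are dominated by the standard tower, so $\tau=[a,c]$ with $a$ not a square. Any steps added below $K_0$ are one-dimensional. So such a $\tau$ is not maximal if and only if it is the upper step of a flat tower with two steps over a rational field of transcendence degree one. By Lemma \ref{lem:two}, these upper steps are those of types II--V.

The conjugacy statements follow from Theorem \ref{thm:main}(b).
\end{proof}

Proposition \ref{prop:finite} and Theorem \ref{thm:P3}(a) prove Theorem \ref{thm:finite}. Note that case (c) includes the step $[a]$ whenever the double plane $w^2=a(s,t)$ is not ruled, since in types II--V the corresponding double cover is ruled.

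\section{Borel subalgebras of $\Der(\kk(X))$}\label{sec:Lie}
Part (a) of Theorem \ref{thm:Lie} is now immediate. By Theorem \ref{thm:main}, the Lie algebra of a connected solvable group lies in $\fg(\tau)$ for some maximal flat tower $\tau$. By Theorem \ref{thm:compare}, there are no inclusions between the algebras $\fg(\tau)$ of distinct maximal flat towers. Part (b) follows from the next two propositions.

\begin{prop}
The Lie algebra $\fj_n=\Lie(\Jonq_n(\kk))$ is a Borel subalgebra of $\Der(\kk(x_1,\ldots,x_n))$.
\end{prop}
\begin{proof}
The algebra $\fj_n$ consists of the vector fields $\sum(a_jx_j+b_j)\p/\p x_j$ with $a_j,b_j\in\kk(x_1,\ldots,x_{j-1})$, and it is solvable. We prove maximality by induction on $n$, the case $n=0$ being trivial. Put $K=\kk(x_1,\ldots,x_{n-1})$, $x=x_n$ and $\p=\p/\p x$. Let $\fh\supset\fj_n$ be solvable, and let $\delta\ne0$ belong to an abelian ideal $\fa$ of $\fh$. The operator $D=(\mathrm{ad}\,\delta)^2$ kills $\fh$. For $c\in K$ we get
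\[0=D(c^2\p)-2cD(c\p)+c^2D(\p)=2\delta(c)^2\p.\]
So $\delta=f\p$ for some $f\in K(x)$. Both $[\p,\delta]=f'\p$ and $[x\p,\delta]=(xf'-f)\p$ commute with $\delta$. Hence $f'/f$ and $xf'/f$ lie in $K$, and so $f\in K$.

Thus $\fa\subset K\p$, and $\fh$ preserves the kernel $K$ of $\fa$. By induction, $\fh$ induces $\fj_{n-1}$ on $K$. An element $h\p\in\fh$ normalizes $\fa$, so $h'\in K$. It follows that $\fh=\fj_n$.
\end{proof}

\begin{prop}
If a flat tower $\tau$ on $L$ is not isomorphic to the standard one, then $\fg(\tau)$ is not a Borel subalgebra of $\Der(L)$.
\end{prop}
\begin{proof}
Take the flat model constructed in Proposition \ref{prop:flat} for $G=G(\tau)$. Let $\fj$ be the space of $M$-derivations $\delta$ of $\tL$ with
\[\delta(x_{ij})=a_{ij}x_{ij}+b_{ij},\qquad a_{ij},b_{ij}\in\tK_{i-1},\]
where $b_{ij}=0$ on toric blocks and $a_{ij}$ is constant on each affine sub-block. It is a solvable $\Gamma$-stable Lie algebra, and $\fg(\tau)\subset\fj^\Gamma\subset\Der(L)$. It suffices to find a $\Gamma$-invariant derivation outside $\fj$ which generates with $\fj$ a solvable algebra.

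Suppose that $K_0\ne\kk$. Extend a nonzero derivation of $K_0$ to $M$, and then to $\tL$ by letting it kill the variables. By (F3), its average over $\Gamma$ multiplies each toric variable by an element of $M$ and preserves the $M$-span of each affine sub-block. So this average normalizes $\fj$. It is nonzero on $K_0$, hence does not lie in $\fj$.

Suppose that $K_0=\kk$, and let the $i$th step be the lowest one that is not an affine line. If $\Gamma$ acts trivially on $\tK_{l-1}$ and the $l$th step is affine, then $\Gamma$ fixes the $dx_{lj}$ by (F2), and so fixes $x_l$ by (F3). Hence $\tK_{i-1}=K_{i-1}$, and the $i$th step is split. Being simple or primitive, it is one-dimensional, so it is $\Gm$. Then $\Gamma$ multiplies $x_i$ by roots of unity, and some power $z=x_i^N$, $N\ge1$, is invariant. The vector field $\p/\p z=(Nz)^{-1}x_i\p/\p x_i$ is $\Gamma$-invariant and does not lie in $\fj$, and the algebra $\fj+K_{i-1}\p/\p z$ is solvable.
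\end{proof}

\end{document}
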